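# Structurally stable principal configurations are $C^\infty$-dense

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gutierrez and Sotomayor found a $C^3$-open class of closed surfaces in $\mathbb R^3$ whose lines of curvature are structurally stable, and proved in 1983 that it is $C^2$-dense. Whether it is $C^3$-dense has remained open. We prove that it is $C^\infty$-dense, for orientable and non-orientable surfaces alike. For oriented surfaces we also prove that it contains every structurally stable immersion. This gives the full analogue of Peixoto's theorem for lines of curvature.

## 1. Introduction

Let $M$ be a closed connected surface and $\mathrm{Imm}(M)$ the space of smooth immersions $M\to\mathbb R^3$. Near an umbilic, the surface is, in a suitable frame, the graph of
$$\tfrac k2(x^2+y^2)+\tfrac a6x^3+\tfrac b2xy^2+\tfrac c6y^3+O(4).$$
The umbilic is *Darbouxian* if $b(b-a)\ne0$ and one of the following holds:
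$$D_1:\ \tfrac ab>\left(\tfrac c{2b}\right)^2+2,\qquad D_2:\ 1<\tfrac ab<\left(\tfrac c{2b}\right)^2+2,\ a\neq 2b,\qquad D_3:\ \tfrac ab<1 .$$
At a point of type $D_i$ each principal foliation has index $\pm\frac12$ and $i$ separatrices. These bound one hyperbolic sector for $D_1$, one hyperbolic and one parabolic sector for $D_2$, and three hyperbolic sectors for $D_3$ [Da, GS1].

For oriented $M$, let $\Sigma\subset\mathrm{Imm}(M)$ consist of the immersions such that:

- **(a)** all umbilics are Darbouxian;
- **(b)** all closed principal lines (*cycles*) are hyperbolic;
- **(c)** the limit set of every principal line consists of umbilics and cycles;
- **(d)** no principal line is an umbilic separatrix at both of its ends.

For non-orientable $M$, we say that $\alpha\in\Sigma$ if its lift to the orientation cover satisfies (a)–(d).

An immersion of an oriented surface is *$C^r$-stable* if, for every sufficiently $C^r$-close smooth immersion, some homeomorphism of $M$ carries the umbilics and the two principal foliations of one to those of the other.

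### Previous results

Gutierrez and Sotomayor proved two theorems for oriented $M$.

- $\Sigma$ is $C^3$-open, and its elements are $C^3$-stable [GS1].
- $\Sigma$ is $C^2$-dense [GS2].

The two topologies do not match. A $C^2$-small change of a surface is only a $C^0$-small change of its principal directions. Raising the class of density from 2 to 3 is Problem 1 in [So] and in [SG], where it is described as "among the most intractable questions in this subject, involving difficulties of Closing Lemma type". Guíñez's density theorem for positive quadratic differential forms [Gu] is also in class $C^2$. The work of Lopes, Sotomayor and Garcia [LSG] aims at a genericity theory for hypersurfaces of $\mathbb R^4$, modelled on this still incomplete theory for surfaces.

### New results

**Theorem A.** *For every closed surface $M$, orientable or not, $\Sigma$ is dense in $\mathrm{Imm}(M)$ in the $C^\infty$ topology.*

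Thus $\Sigma$ is open and dense in the $C^r$ topology for every $3\le r\le\infty$. In particular, a generic embedded surface, or a generic ovaloid, has no nontrivially recurrent line of curvature.

**Theorem B.** *For $M$ oriented and $\alpha\in\mathrm{Imm}(M)$, the following are equivalent: $\alpha\in\Sigma$; $\alpha$ is $C^3$-stable; $\alpha$ is $C^\infty$-stable.*

### Method

Peixoto [Pe] removes recurrence by rotating a vector field in one sense only. A normal variation $\varphi$ of a surface rotates the principal directions $e_1,e_2$ at a rate proportional to $\operatorname{Hess}\varphi(e_1,e_2)$, which changes sign when $\varphi$ has small support. So the method appears to be unavailable.

We allow tangential variations as well. This gives an underdetermined linear operator, with three unknowns and two outputs. We show that at generic points it has a right inverse that is a *differential* operator. Hence both principal line fields can be turned in any prescribed senses by $C^\infty$-small local deformations (Sections 2 and 3). The principle that generic underdetermined operators can be inverted in this way is Gromov's [Gr, §2.3.8]; here it has to be verified for one particular operator.

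Sections 4 and 5 contain the dynamical argument, which builds on ideas of Peixoto and on Duff's rotated vector fields [Du]. It does not use or prove a closing lemma through a prescribed recurrent point. Section 6 proves Theorem B.

Besides the results quoted above and standard transversality theory, we use Schwartz's theorem [Sc]: *a minimal set of a $C^2$ flow on a closed connected surface is a fixed point, a closed orbit, or the whole surface, which is then a torus.*

## 2. Inverting the variation of the principal directions

Near a non-umbilic point of $\alpha$, choose a unit normal $\nu$ and principal coordinates $(u,v)$:
$$I=E\,du^2+G\,dv^2,\qquad II=\kappa E\,du^2+\lambda G\,dv^2,\qquad \Delta:=\kappa-\lambda\neq0 .$$
The Codazzi equations are
$$\Gamma_1:=\frac{E_v}{2E}=-\frac{\kappa_v}{\Delta},\qquad \Gamma_2:=\frac{G_u}{2G}=\frac{\lambda_u}{\Delta}.\tag{1}$$

Let $W=\varphi\nu+\eta\alpha_u+\xi\alpha_v$. Define $\Lambda=(\Lambda_1,\Lambda_2)$ by requiring the principal directions of $\alpha+tW$ to be spanned by
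$$\partial_u+(t\Lambda_1W+O(t^2))\,\partial_v\quad\text{and}\quad\partial_v+(t\Lambda_2W+O(t^2))\,\partial_u .$$
To first order, the normal part of $W$ changes $I$ by $-2\varphi\, II$ and $II$ by $\operatorname{Hess}\varphi-\varphi\,III$. The only new off-diagonal term is therefore
$$L\varphi=\varphi_{uv}-\Gamma_1\varphi_u-\Gamma_2\varphi_v .$$
The tangential part acts to first order as a reparametrization. Hence
$$\Lambda_1W=\frac{L\varphi}{G\Delta}-\xi_u,\qquad \Lambda_2W=-\frac{L\varphi}{E\Delta}-\eta_v .\tag{2}$$

**Definition.** A non-umbilic point is *flexible* if, in some principal coordinates around it, there is a linear differential operator $R$ with smooth coefficients such that $\Lambda\circ R=\mathrm{id}$.

Flexible points form an open set. To give a criterion for flexibility, put
$$A=E\kappa_u,\quad B=G\lambda_v,\quad H=EG\Delta^2,\quad \rho=A^2/H,\quad \sigma=B^2/H,\quad K=(\log\rho)_{uv}.$$
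Where $A$, $B$ and $K$ are nonzero, put
$$p_1=(\log\sigma)_u,\qquad p_2=(\log|B/A|)_u,\qquad p_3=p_2-K_u/K,$$
$$r_1=p_1+p_2,\qquad r_0=(p_1)_u+p_1p_2,$$
$$c_2=r_1+p_3,\qquad c_1=(r_1)_u+r_0+p_3r_1,\qquad c_0=(r_0)_u+p_3r_0 .$$
These are chosen so that
$$(\partial_u+p_3)(\partial_u+p_2)(\partial_u+p_1)=\partial_u^3+c_2\partial_u^2+c_1\partial_u+c_0.\tag{3}$$
Finally let
$$Z=\det\big(\partial_v^{\,j}c_i\big)_{j=1,2,3;\ i=0,1,2}.$$

**Proposition 1.** *A point at which $A,B,K,Z$ are all nonzero is flexible.*

*Proof.* Let $w=1/(G\Delta)$. Then
$$wL\varphi=\partial_u(w\varphi_v-\Gamma_1w\varphi)-(w_u+\Gamma_2w)\varphi_v+(\Gamma_1w)_u\varphi .$$
By (1), $w_u/w=-(\kappa_u+\lambda_u)/\Delta$. Therefore
$$-(w_u+\Gamma_2w)=\frac AH,\qquad (\Gamma_1w)_u=w\Big(-\frac{\kappa_{uv}}\Delta+\frac{2\kappa_u\kappa_v}{\Delta^2}\Big)=-\frac{A_v}H .$$
This gives the first identity below, and the second follows by symmetry:
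$$\frac{L\varphi}{G\Delta}=\rho\,\partial_v\Big(\frac\varphi A\Big)+\partial_u(\cdots),\qquad -\frac{L\varphi}{E\Delta}=\sigma\,\partial_u\Big(\frac\varphi B\Big)+\partial_v(\cdots).\tag{4}$$
The dots denote differential operators applied to $\varphi$.

Let $\mathcal D$ be the ring of germs of scalar linear differential operators at the point. In the rest of this proof products are compositions, and functions act by multiplication. The set
$$\mathcal M=\{\Lambda\circ R: R\in\mathcal D^3\}\subset\mathcal D^2$$
is a right $\mathcal D$-module. We must show that it contains $(1,0)$ and $(0,1)$. By (2) and (4), it contains
$$(\partial_u,0),\qquad(0,\partial_v),\qquad\big(\rho\,\partial_v,\ \sigma\,\partial_u\tfrac AB\big).$$

Multiply the third element on the right by $\rho^{-1}\partial_uK^{-1}$, and use the identity
$$\rho\,\partial_v\,\rho^{-1}\partial_u=\partial_u\big(\partial_v-(\log\rho)_v\big)+K .$$
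Subtracting a right multiple of $(\partial_u,0)$, we obtain
$$(1,S)\in\mathcal M,\qquad S=\sigma\,\partial_u\,\tfrac H{AB}\,\partial_u\,K^{-1}.$$

It now suffices to show that the right ideal $\mathcal I=\{T:(0,T)\in\mathcal M\}$ contains $1$. It contains $\partial_v$. It also contains $S\partial_u$, because $(0,S\partial_u)=(1,S)\partial_u-(\partial_u,0)$. Hence it contains
$$T_0=S\,\partial_u\,\tfrac{AK}B=(\partial_u-p_1)(\partial_u-p_2)(\partial_u-p_3)=\partial_u^3-\partial_u^2\circ c_2+\partial_u\circ c_1-c_0 .$$
The last equality follows by taking formal adjoints in (3).

Since $\partial_v\in\mathcal I$, the ideal is closed under commutation with $\partial_v$. It therefore contains
$$T_j=-\partial_u^2\circ c_2^{(j)}+\partial_u\circ c_1^{(j)}-c_0^{(j)},\qquad j=1,2,3,$$
where $c_i^{(j)}$ is the $j$-th $v$-derivative of $c_i$. As $Z\ne0$, there are smooth functions $g_j$ with $\sum_jT_j\circ g_j=1$. ∎

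## 3. Generic flexibility and twists

A *deformation* of $\alpha$ is a smooth family $\alpha_t$ with $\alpha_0=\alpha$ that equals $\alpha$ outside a compact set of non-umbilic points, its *support*. We always take $|t|$ so small that no new umbilics appear.

**Proposition 2.** *There is a $C^\infty$-dense set of immersions, called admissible, with these properties:*

1. *their umbilics are Darbouxian;*
2. *their flexible points are dense in every principal line;*
3. *every deformation of an admissible immersion is admissible for small $t$.*

*Proof.* **Monge coefficients.** At a non-umbilic point, choose one of the finitely many orthonormal frames $(e_1,e_2,\nu)$ with $e_1,e_2$ principal, in either order. In this frame the surface is a graph $z=h(x,y)$. Write $h_{ij}=\partial_x^i\partial_y^jh(0)$. Then $h_{11}=0$. We regard the other $h_{ij}$ with $i+j\ge2$ as independent variables, and call $i+j$ the *order* of $h_{ij}$.

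When the frame moves with unit speed along the first principal line, $h$ changes at the rate
$$\nabla_1h=h_x-h_{20}(x+hh_x)+\frac{h_{21}}{h_{20}-h_{02}}(xh_y-yh_x).$$
The three terms come from translation, from the turning of $\nu$, and from the rotation about $\nu$ that keeps $h_{11}=0$. There is a symmetric formula for $\nabla_2$. Thus $\nabla_1,\nabla_2$ are derivations of $\mathcal R=\mathbb R[h_{ij}][(h_{20}-h_{02})^{-1}]$, and
$$\nabla_1h_{ij}=h_{i+1,j}+\cdots,\qquad\nabla_2h_{ij}=h_{i,j+1}+\cdots.\tag{5}$$
Here and below, dots denote terms involving only variables of lower order than the leading ones.

Normalize principal coordinates centred at the point by $E(u,0)=G(0,v)=1$. We have $\partial_u=\sqrt E\,\nabla_1$ and $\partial_v=\sqrt G\,\nabla_2$. By induction using (1) and (5), the $n$-th derivatives of $E,G,\kappa,\lambda$ at the origin are universal elements of $\mathcal R$ of order at most $n+2$. Moreover,
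$$\partial_u^i\partial_v^j\kappa=h_{i+2,j}+\cdots,\qquad\partial_u^i\partial_v^j\lambda=h_{i,j+2}+\cdots.$$
So at the origin $A=h_{30}$ and $B=h_{03}$, while $K$ and $Z$ are rational functions of the variables of order at most $9$.

**$K$ and $Z$ are not identically zero.** The leading terms are
$$K=\frac{2h_{41}}{h_{30}}+\cdots,\qquad p_1=\frac{2h_{13}}{h_{03}}+\cdots,$$
$$p_2=\frac{h_{13}}{h_{03}}-\frac{h_{40}}{h_{30}}+\cdots,\qquad p_3=-\frac{2h_{51}}{h_{30}K}+\cdots .$$
Each derivative in $u$ or $v$ raises the corresponding index of the leading variables. In particular $K\not\equiv0$.

Among the entries of the matrix defining $Z$, the variable $h_{36}$ occurs only in $\partial_v^3c_0$, with coefficient $2/h_{03}$. So it suffices to show that the cofactor
$$(c_1)_v(c_2)_{vv}-(c_2)_v(c_1)_{vv}$$
is nonzero. In this cofactor $h_{53}$ occurs only through $(p_3)_{vv}$, whose coefficient is
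$$(c_1)_v-r_1(c_2)_v=(r_1)_{uv}+(r_0)_v+(p_3-r_1)(r_1)_v .$$
In this last expression $h_{24}$ has coefficient $3/h_{03}+2/h_{03}\neq0$. Hence $Z\not\equiv0$.

**Transversality.** By Proposition 1, there is a nonzero polynomial $Q$ in the variables of order at most $9$ such that a point is flexible whenever $Q\ne0$ in one of its frames. Let $Q_1,\dots,Q_l$ be the irreducible factors of $Q$ other than $h_{20}-h_{02}$.

Let $h_{ij}$ be a variable of highest order occurring in $Q_n$. By (5), the coefficient of $h_{i+1,j}$ in $\nabla_1Q_n$ is $\partial Q_n/\partial h_{ij}$. Hence $Q_n$ does not divide $\nabla_1Q_n$. It follows that
$$Y=\bigcup_n\{Q_n=\nabla_1Q_n=0\}$$
has codimension at least $2$ in the space $\mathcal H$ of coefficients of order at most $10$ with $h_{20}\ne h_{02}$. Fix a Whitney stratification of the closed semialgebraic subset $Y\subset\mathcal H$.

Call $\alpha$ admissible if its umbilics are Darbouxian and the map from its surface of principal frames to $\mathcal H$ is transverse to all the strata.

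The framed non-umbilic $10$-jets form a finite cover of an open subset of $J^{10}(M,\mathbb R^3)$, and they map submersively to $\mathcal H$. The non-Darbouxian umbilic $3$-jets form a semialgebraic set of codimension $3$. By Thom's transversality theorem, admissible immersions are therefore dense. Property 3 holds because transversality to a closed Whitney stratified set is an open condition on compact sets [Tr].

Suppose that an arc of a principal line has no flexible point. Frame it with $e_1$ tangent. Then $Q$ vanishes on the arc, so some $Q_n$ vanishes on a subarc, and then so does $\nabla_1Q_n$. For admissible $\alpha$ this is impossible, because the preimage of $Y$ is countable. This proves property 2. ∎

Let $N\to M$ be the orientation double cover; it has two components if $M$ is orientable. The surface $N$ is canonically oriented, so $\alpha$ has a canonical unit normal on $N$. Let $\mathcal F$ be the foliation of $N$, singular at the umbilics, that belongs to the smaller principal curvature. Reversing the normal exchanges the smaller and larger curvatures. So *the single foliation $\mathcal F$ describes both families of principal lines of $M$*.

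For a deformation $\alpha_t$, let $\theta_t$ be the small oriented angle from $\mathcal F(\alpha)$ to $\mathcal F(\alpha_t)$, measured in the metric of $\alpha$. A *twist* is a deformation, defined for $|t|\le\varepsilon$, such that $\partial_t\theta_t\ge0$ everywhere. It is *centred* at $p\in M$ if $\partial_t\theta_t>0$ at both points of $N$ over $p$, for all these $t$.

**Proposition 3.** *Given a compact set of flexible points and a neighbourhood $O$ of it, there is a twist supported in $O$ and centred at every point of the set.*

*Proof.* Choose finitely many smooth functions $\chi_i\ge0$ whose positivity sets cover the compact set. Take each to be supported in $O$ and in a chart where $\Lambda$ has a differential right inverse. Let $d$ bound the orders of these inverses, and put $n=d+2$.

On the two sheets of $N$ over such a chart, the initial angular velocities produced by a variation $W$ are $\pm\sqrt{G/E}\,\Lambda_1W$ and $\pm\sqrt{E/G}\,\Lambda_2W$. The right inverse therefore gives a variation $W_i$, supported in $\operatorname{supp}\chi_i$, whose initial angular velocity is $\chi_i^{2n}$ on both sheets.

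Derivatives of $\chi_i^{2n}$ of order at most $n$ are $O(\chi_i^n)$. Thus $W=\sum W_i$ and $F=\sum\chi_i^{2n}$ satisfy $|j^2W|^2\le CF$ pointwise, where $j^2W$ is the $2$-jet.

Put $\alpha_t=\alpha+tW$. The angle $\theta_t(x)$ is a smooth function of $x$ and $t\,j^2W(x)$. Hence, uniformly in $x$ and for small $|t|$,
$$\partial_t\theta_t=F+O\big(|t|\,|j^2W|^2\big)\ge F/2 .\qquad∎$$

## 4. The principal flow

Let $\alpha$ be admissible. Let $X$ be the set of pairs consisting of a non-umbilic point of $N$ and an orientation of $\mathcal F$ at that point. It is a double cover of the non-umbilic part of $N$, from which it inherits an orientation. It carries an oriented foliation.

Filling in the punctures gives a closed oriented surface $\bar X$. We call the added points *singular*. Choose a smooth vector field $V$ on $\bar X$ that directs the foliation and vanishes exactly at the singular points. We take $\iota_*V=-V$, where $\iota$ is the deck involution of $X\to N$. Since $\iota$ preserves the orientation of $X$, it exchanges the left and right sides of orbits.

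For a deformation $\alpha_t$, rotating $V$ by $\theta_t$ gives a field $V_t$ on the same surface that describes $\mathcal F(\alpha_t)$. Its flow is denoted by $\phi^t_s$. We apply the words *flexible*, *centred* and *support* in $X$ through the projection to $M$. Since $X$ is oriented, holonomy maps between transversals preserve the direction from right to left.

Near a singular point, finitely many incoming and outgoing local separatrices bound open hyperbolic and parabolic sectors. A parabolic sector is either attracting and bounded by incoming separatrices, or repelling and bounded by outgoing ones.

From now on, a *separatrix* is the whole orbit of an outgoing local separatrix. Its image under $\iota$ is an *incoming separatrix*. A *connection* is an orbit that is both. Connections are closed subsets of $X$, are permuted by $\iota$, and meet each compact transversal in a finite set.

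The projections of the connections to $M$ cross any other principal line at isolated points of that line. With Propositions 2 and 3 this gives:

> **(T)** Every orbit contains the centre of a twist. If the orbit is not a connection, the support can be chosen disjoint from all connections.

A *trap* is a compact transversal interval $I$ with a continuous function $\tau:I\to(0,\infty)$ such that $y\mapsto\phi_{\tau(y)}(y)$ maps $I$ into its interior. This map is increasing. So an orbit that meets a trap has a closed orbit as its $\omega$-limit set.

An orbit, or a point on it, is *captured* if it meets a trap or ends in an attracting parabolic sector. Incoming separatrices are not captured. Capture is stable: if $x$ is captured for $V$, then a neighbourhood of $x$ is captured for $V_t$, for any deformation and all small $t$.

### Two facts about a single flow

The next two lemmas are versions of classical arguments; compare [Pe] and [PM, Ch. 4].

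**Lemma 4.** *Let $J\subset X$ be a compact transversal interval or a closed transversal, and $P$ its first-return map. There is a finite set $\mathcal E\subset J$ such that, on each component of $J\setminus\mathcal E$, either $P$ is nowhere defined, or $P$ is everywhere defined with continuous return time. For a closed transversal, $\mathcal E$ lies on incoming separatrices.*

*Proof.* Let $\mathcal E$ consist of $\partial J$, the points whose first return lies in $\partial J$, and the last point in $J$ of each incoming separatrix that meets $J$. In $J\setminus\mathcal E$ the domain of $P$ is open and the return time is continuous.

Suppose a component of this domain has an endpoint $b\notin\mathcal E$. Then $b$ never returns to $J$. Its orbit cannot end in a parabolic sector, since nearby points would then not return either. It is not an incoming separatrix, since $b\notin\mathcal E$. So it has an $\omega$-limit point in $X$, and it crosses some compact transversal interval $J'$, disjoint from $J$, infinitely often.

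The open orbit arcs from $y$ to $P(y)$ are pairwise disjoint, so at most two of them contain an endpoint of $J'$. The number of their crossings with $J'$ is therefore constant for $y$ in the component and near $b$. But this number tends to infinity as $y\to b$, a contradiction. ∎

A *one-sided return* at $q\in X$ consists of a transversal $[0,b]$ with $0=q$, on either side of the orbit of $q$, and a holonomy map
$$P:(0,b']\to(0,b),\qquad P(y)=\phi_{\tau(y)}(y),$$
where $0<b'<b$, the time $\tau>0$ is continuous, and $P(y)\to0$ as $y\to0$.

**Lemma 5.** *Let $\gamma$ be a non-closed orbit, let $q\in\omega(\gamma)\cap X$, and let $J$ be a compact transversal interval with $q$ in its interior.*

1. *If $q$ is isolated in $\omega(\gamma)\cap J$, there are a one-sided return $P$ at $q$ and $x\in(0,b')$ such that $P(x)<x$ and $\gamma$ meets $(0,x)$.*
2. *Otherwise $\gamma$ crosses some closed transversal infinitely often in forward time.*

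*Proof.* Let $x_1,x_2,\dots$ be successive crossings of $\gamma$ with $J$.

In case 1, shrink $J$ so that $x_n\to q$. Choose a side of $q$ containing infinitely many $x_n$. By Lemma 4, the first-return map is defined, continuous and increasing on this side near $q$. Since it sends $x_n$ to $x_{n+1}$, it is a one-sided return. The $x_n$ eventually stay on this side and are monotone, so they decrease to $0$. Take $x=x_n$ with $n$ large.

In case 2, choose three points of $\omega(\gamma)\cap J$. The middle one lies strictly between two crossings. So it has a neighbourhood covered by finitely many of the segments $[x_n,x_{n+1}]\subset J$. One of these segments is therefore crossed infinitely often.

Choose $z$ in this segment close to $x_n$. Join $z$ to $x_{n+1}$ by a diagonal of the thin flow box between the return arcs of $z$ and $x_n$. Return to $z$ along $J$, and smooth the two corners. Since holonomy preserves orientation, the result is a closed transversal. Every orbit crossing the open segment meets it within a bounded time. ∎

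### Three facts about twists

Fix a twist, a point $o\in X$, and a compact interval $J$ transverse to all $V_t$. Give $J$ a coordinate $y$ that increases to the left. By the implicit function theorem, an interior crossing of the forward orbit of $o$ with $J$ has a unique local continuation
$$y(t)=\phi^t_{s(t)}(o),\qquad s(t)>0.$$

**Lemma 6.** *We have $y'(t)\ge0$, with strict inequality if the orbit arc contains a centre of the twist. If $J$ is a sufficiently short transversal through a centre, there is $m>0$ such that $y'(t)\ge m$ for all such arcs that start on $J$ or outside the support, whatever their length.*

*Proof.* Let $\Omega$ be a positive area form, and put $f(s)=\Omega(V_t,\partial_t\phi^t_s(o))$. The variational equation gives
$$f'=(\operatorname{div}V_t)f+\Omega(V_t,\partial_tV_t),\qquad f(0)=0,\qquad f(s(t))=\Omega(V_t,\partial_y)\,y'(t).$$
The term $\Omega(V_t,\partial_tV_t)$ is a positive multiple of $\partial_t\theta_t$. This proves the first assertion.

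In the second assertion, each arc spends a final time interval of fixed length in a region where this term is bounded below by a positive constant. At the start of that interval $f\ge0$, so $f(s(t))$ has a uniform positive lower bound. ∎

**Lemma 7.** *Suppose $y(t)$ is defined on $[0,t_*)$, with $t_*<\varepsilon$, and stays in a compact subset of the interior of $J$. If the forward $V_{t_*}$-orbit of $o$ crosses a closed transversal infinitely often, then $y(t)$ continues past $t_*$.*

*Proof.* In a collar of the closed transversal choose a coordinate $r$ with $dr(V_{t_*})>0$. Let $\zeta=\beta(r)\,dr$, where $\beta\ge0$ is a bump function of integral $1$. This is a closed form on $X$, and $\zeta(V_t)\ge0$ for $t$ near $t_*$.

By Stokes' theorem, the integrals of $\zeta$ over the orbit arcs from $o$ to $y(t)$ and from $o$ to $y(0)$ differ by an integral over a segment of $J$. So these integrals are bounded. If $s(t_n)\to\infty$ for some $t_n\to t_*$, they would be unbounded, because $\zeta$ has infinite integral along the forward $V_{t_*}$-orbit.

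Hence $s(t)$ has a finite accumulation value $s_*$ as $t\to t_*$. The implicit function theorem at $(t_*,s_*)$ gives a branch of crossings defined near $t_*$. It agrees with the given one at some $t<t_*$, and so continues it by local uniqueness. ∎

**Lemma 8.** *Let $P$ be a one-sided return at $q$, with $P(x)<x$ for some $x\in(0,b')$. For any twist centred at $q$, the interval $[0,x]$ is a trap of $V_t$ for all small $t>0$ if the return is on the left, and for all small $t<0$ if it is on the right.*

*Proof.* The two cases are symmetric, so take the left. Extend the transversal slightly past $q$, and pull $V_t$ back to a planar strip by the local diffeomorphism $(s,y)\mapsto\phi^0_s(y)$. Then $V=\partial_s$. For small $t>0$ the $y$-component of $V_t$ is nonnegative everywhere and positive at $(0,0)$.

Consider the region
$$\mathcal B=\{0<y<b',\ 0<s<\tau(y)\}.$$
Its sides $s=0$ and $s=\tau(y)$ map into a compact transversal. So for small $t$ the field $V_t$ crosses both sides in the same direction as $V$. Also, for small $t$, the $V_t$-orbit of $(0,x)$ crosses $\mathcal B$ and leaves at a height $x'$ with $P(x')<x$.

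For $0\le y<x$, the $V_t$-orbit of $(0,y)$ enters $\mathcal B$ below that orbit. Its height immediately becomes positive and never decreases. So it remains in a compact set for as long as it stays in $\mathcal B$. The strip contains no zero of $V_t$, so by the Poincaré–Bendixson theorem the orbit leaves $\mathcal B$. It can do so only transversally through $s=\tau(y)$, at a height in $(0,x']$. This defines a continuous holonomy $[0,x]\to(0,x)$. ∎

## 5. Proof of Theorem A

Let $\mathcal U\subset\mathrm{Imm}(M)$ be open and nonempty, and choose an admissible $\alpha^0\in\mathcal U$. Let $\mathcal N$ be the set of admissible immersions in $\mathcal U$ that have the same umbilics as $\alpha^0$ and coincide with $\alpha^0$ near them. Small deformations of elements of $\mathcal N$ stay in $\mathcal N$. All elements of $\mathcal N$ have the same finite number of separatrices.

Call $\alpha\in\mathcal N$ *extremal* if it maximizes the number of captured separatrices and, subject to this, the number of connections. Call a separatrix *free* if it is neither captured nor a connection. Since capture is stable, an extremal immersion has two properties.

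- **(E1)** No small deformation captures an additional separatrix.
- **(E2)** A small deformation whose support misses the connections is again extremal, and free separatrices remain free.

Let $\alpha$ be extremal. Steps 1–4 show that all its separatrices are captured.

### Step 1. The limit set of a free separatrix

*If $\gamma$ is free, then $\omega(\gamma)\cap X$ is nonempty and has no transversally isolated point, and $\gamma$ crosses a closed transversal infinitely often.*

A free separatrix does not tend to a singular point, so $\omega(\gamma)\cap X\ne\emptyset$. Suppose a point $q$ of this set is isolated on a transversal. Slide $q$ along its orbit to the centre of a twist. By Lemmas 5(1) and 8, the twist creates a trap $[0,x]$. For small $t$ the continuation of $\gamma$ still meets $(0,x)$. This contradicts (E1). The last assertion now follows from Lemma 5(2).

### Step 2. Incoming separatrices accumulate on this limit set

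*Let $\gamma$ be free and let $C$ be a closed transversal that it crosses infinitely often. Then $\omega(\gamma)\cap C$ lies in the closure $\mathcal S$ of the union of the incoming separatrices.*

Let $P$ be the first-return map of $C$. The set $\mathcal S$ is invariant. By Lemma 4, $P$ is defined on every component of $C\setminus\mathcal S$ met by $\gamma$, and maps it continuously into another such component.

Suppose a component $I$ meets $\omega(\gamma)$. If $I=C$, then $P$ is a homeomorphism of $C$. Then $\gamma$ crosses $C$ infinitely often in backward time, which is impossible for a separatrix.

So $I$ is an open interval. Since $\gamma$ returns to $I$, some iterate $P^n$ maps $I$ increasingly into itself. The crossings of $\gamma$ with $C$ form $n$ forward orbits of $P^n$. Each of these that enters $I$ stays there and is monotone. Hence $\omega(\gamma)\cap I$ is finite and nonempty, contradicting Step 1.

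### Step 3. There is no free separatrix

Suppose $\gamma$ is free, and take $C$ as above. By Step 1 the set $\omega(\gamma)\cap C$ is infinite, so it contains a point $q$ that lies on no connection. By (T), after sliding $q$ along its orbit, there is a twist centred at $q$ whose support misses the connections. By Step 2 there is a separatrix $\delta$ with $\iota q\in\overline\delta$.

We claim that $\delta$ is free. It is not a connection, because connections are closed in $X$ and $\iota q$ lies on none. If $\delta$ were captured, every point of $\overline\delta\cap X$ would be captured, and hence so would a neighbourhood of $\iota q$. But the incoming separatrix $\iota\gamma$ meets every such neighbourhood. This proves the claim.

By (E2), we may shrink $\varepsilon$ so that for all $|t|\le\varepsilon$ the immersion $\alpha_t$ is extremal and the continuations $\gamma_t,\delta_t$ are free. By Step 1 applied to $\alpha_t$, each of them crosses a closed transversal infinitely often.

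Take a short transversal $J$ through $q$ and $m>0$ as in Lemma 6. Choose interior points
$$x\in\gamma\cap J,\qquad z\in\iota\delta\cap J,\qquad |x-z|<m\varepsilon .$$
They are distinct, since $\gamma$ is not a connection. Assume $x<z$; the other case is the same with negative $t$.

Continue these crossings as $x(t)\in\gamma_t$ and $z(t)\in\iota\delta_t$. As base points use points on the initial parts of $\gamma$ and $\delta$, before these reach the support. Since $\iota$ exchanges left and right, Lemma 6 gives
$$x'(t)\ge m,\qquad z'(t)\le0 .$$

Let $[0,t_*)$ be the maximal interval on which both continuations exist and $x(t)<z(t)$. On it both stay in $[x,z]$, and $t_*\le(z-x)/m<\varepsilon$. By Lemma 7, both continue past $t_*$. Hence $x(t_*)=z(t_*)$. So $\gamma_{t_*}$ is a connection, although it is free. This is a contradiction.

### Step 4. There is no connection

Let $\gamma$ be a connection, and consider the sector on its left at its terminal point. If this sector is hyperbolic, let $\gamma^+$ be the separatrix that forms its other side.

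Suppose that the sector is parabolic, or that $\gamma^+$ is captured. Apply a twist centred on $\gamma$. Near the terminal point, $V_t=V$. By Lemma 6, for small $t>0$ the orbit $\gamma_t$ arrives there strictly to the left of $\gamma$, at a distance tending to $0$ with $t$. It then either ends in the parabolic sector or passes close to a fixed initial point of $\gamma^+$. In both cases it is captured for small $t$, contradicting (E1).

By Step 3, it follows that $\gamma\mapsto\gamma^+$ maps the finite set of connections into itself. If this set is nonempty, the map has a periodic element $\gamma$. Following the corresponding connections and hyperbolic sectors gives a one-sided return $P$ on the left at a flexible point $q\in\gamma$. There are three cases.

*Case 1: $P(x)<x$ for some $x\in(0,b')$.* Apply a twist centred at $q$. For small $t>0$, the interval $[0,x]$ is a trap by Lemma 8, and $\gamma_t$ meets it by Lemma 6. This contradicts (E1).

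*Case 2: $P(x)>x$ for some $x\in(0,b')$.* Then $\iota P^{-1}\iota$ is a one-sided return on the right at $\iota q$ that satisfies the inequality of Case 1. The same argument, with $t<0$, applies to the connection $\iota\gamma$.

*Case 3: $P$ is the identity.* Fix $x\in(0,b')$; its orbit is closed. Apply a twist centred on this orbit whose support misses the connections. For small $t$ the immersion is extremal by (E2). The one-sided return persists: arcs starting close to $0$ miss the support, and the remaining arcs form a compact family. By Lemma 6, it no longer fixes $x$ when $t\ne0$. We are back in Case 1 or 2.

Thus all separatrices of $\alpha$ are captured.

### Step 5. Immersions without umbilics

If $\alpha^0$ has no umbilics, Steps 1–4 are vacuous and $X$ is a union of at most four tori. In this case choose $\alpha\in\mathcal N$ to maximize the number of components $X_0$ of $X$ for which $X_0\cup\iota X_0$ contains a trap. Small deformations are again maximizers. We claim that every component is counted.

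Suppose $X_0$ is not. Take a twist centred at a point $q\in X_0$, with $\varepsilon$ small. We first show that some $V_t$ has a closed orbit in $X_0$. Otherwise every $V_t$ is minimal on $X_0$, by Schwartz's theorem. By Lemma 5(2), each of its forward orbits crosses a closed transversal infinitely often. With $J$ and $m$ as in Lemma 6, choose a return $x\in J$ of the orbit of $q$ with $0<q-x<m\varepsilon$. The argument of Step 3, with base point $q$ and $z(t)\equiv q$, gives $x(t_*)=q$. This is a closed orbit, a contradiction.

So we may assume that $X_0$ contains a closed orbit. Its Poincaré map gives a one-sided return at a flexible point. If this return is the identity, apply a twist centred on a neighbouring closed orbit, with support missing the first one. As in Case 3, the return is then no longer the identity. Lemma 8 now creates a trap in $X_0$ or in $\iota X_0$. This contradicts maximality and proves the claim.

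With or without umbilics, we have found $\alpha\in\mathcal N$ such that $\alpha$ and all its small deformations satisfy:

> **(∗)** All separatrices are captured, and every component of $\bar X$ contains a singular point or a closed orbit.

### Step 6. Conditions (a)–(d)

Condition (a) holds throughout $\mathcal N$, and (∗) implies (d).

Property (∗) also implies (c). Let $\gamma$ be an orbit that does not tend to a singular point in forward time. Suppose $\omega(\gamma)$ contains a singular point. Then $\gamma$ passes through a hyperbolic sector arbitrarily close to that point, so it accumulates on a separatrix. Since the separatrix is captured, so is $\gamma$. Then $\omega(\gamma)$ is a closed orbit, a contradiction.

Hence $\omega(\gamma)$ is a compact subset of $X$. By Schwartz's theorem and (∗), it contains a closed orbit. By monotonicity of the Poincaré map of that orbit, it equals that orbit. Backward limit sets are handled by $\iota$.

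It remains to obtain (b) by a small deformation. Take disjoint small open discs around the umbilics of $N$. None of them contains a closed leaf, since such a leaf would bound a disc of total index $1$. Thus every closed orbit of every small deformation meets the compact set $X_c\subset X$ lying over the complement of the discs.

Every orbit contains a flexible point. By compactness of $X_c$, there is a compact set of flexible points whose interior is reached, within a bounded time, by every orbit starting in $X_c$. Take a twist centred on this whole set. For all small $t$, every closed orbit of $V_t$ then contains a centre.

Let $P_t(y)$ be the local family of Poincaré maps near a closed orbit of some $V_{t_0}$. By Lemma 6, $\partial_tP_t>0$ there. So the solutions of $P_t(y)=y$ form a smooth graph $t=g(y)$. The non-hyperbolic closed orbits on this graph correspond to critical points of $g$.

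The space of triples (parameter, periodic point, period) is second countable, so countably many such graphs account for all closed orbits. By Sard's theorem, for almost every small $t$ all closed orbits of $V_t$ are hyperbolic. For such $t$ we have $\alpha_t\in\Sigma\cap\mathcal U$. This proves Theorem A. ∎

## 6. Proof of Theorem B

Elements of $\Sigma$ are $C^3$-stable by [GS1], and $C^3$-stability implies $C^\infty$-stability. Let $\alpha$ be $C^\infty$-stable. By Theorem A, its principal configuration is homeomorphic to that of an element of $\Sigma$.

An element of $\Sigma$ has finitely many cycles. Indeed, by (b)–(d), each of its separatrices ends in a parabolic sector or tends to an attracting hyperbolic closed orbit. Every other orbit does the same, or is a hyperbolic closed orbit, or is an incoming separatrix. In the last case nearby orbits enter a parabolic sector or follow a separatrix. So each point of $X_c$ has a neighbourhood meeting only finitely many closed orbits, and compactness applies.

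Consequently the following numbers are finite and constant near $\alpha$: the number of umbilics, the number of umbilics of each topological type, and the number of cycles of each foliation.

**Condition (a).** Let $h_3$ be the cubic part of the graph function at an umbilic $p$. The expression $b(b-a)$ is a positive multiple of the Jacobian determinant of
$$\big((h_3)_{yy}-(h_3)_{xx},\ (h_3)_{xy}\big).$$
This Jacobian is a nondegenerate indefinite quadratic form in $h_3$. In the normal form of Section 1,
$$x(h_3)_y-y(h_3)_x=-\tfrac12y\big(by^2-cxy+(a-2b)x^2\big),$$
and the map from $h_3$ to this cubic is a linear automorphism of the space of cubics.

The umbilic is Darbouxian exactly when the Jacobian is nonzero and this cubic has simple roots. The sign of the Jacobian distinguishes $D_3$ from the other types. The number of real roots distinguishes $D_1$ from the other types. Hence a non-Darbouxian $h_3$ is a limit of Darbouxian cubics of two different types.

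Realize these by small perturbations supported in a disc containing no umbilic other than $p$. No new umbilics appear, since their total number is constant. The two perturbations then have different numbers of umbilics of some type, a contradiction. So (a) holds.

**Conditions (c) and (d).** Given (a), these are preserved by homeomorphisms of principal configurations, because separatrices are the boundaries of hyperbolic sectors. So they hold for $\alpha$.

**Condition (b).** Suppose $\gamma$ is a non-hyperbolic cycle. Take Fermi coordinates $(s,y)$ along it. Let $\nu(s)$ be the normal, and let $\kappa(s)$ and $\lambda(s)$ be the principal curvatures along and across $\gamma$. By (1), the logarithm of the multiplier of a cycle is
$$\mu=\oint\frac{d\lambda}{\kappa-\lambda}=\oint\frac{d\kappa}{\kappa-\lambda},$$
as in [GS1].

Let $f,g$ be periodic functions with $\oint g\,\alpha_s(s,0)\,ds=0$. Let $w(s)$ be a periodic primitive of $g\,\alpha_s(s,0)$, and let $\chi$ be a cutoff equal to $1$ near $0$. Consider
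$$\alpha+\chi(y)\Big(\epsilon\,w(s)+\tfrac12\,t\,f(s)\,y^2\,\nu(s)\Big).$$
The normal along $y=0$ is unchanged. So $\gamma$ remains a cycle, with principal curvatures $\kappa/(1+\epsilon g)$ and $\lambda+tf$. We claim that $\mu$ takes both signs for arbitrarily small $(\epsilon,t)$.

If $\kappa$ is not constant, take $\epsilon=0$ and $f=\kappa'$. Then at $t=0$,
$$\partial_t\mu=\oint\frac{\kappa'^2}{(\kappa-\lambda)^2}\,ds>0 .$$

If $\kappa$ is constant, we may assume $\kappa\neq0$ after an inversion of $\mathbb R^3$, since inversions preserve umbilics and principal lines. Choose a nonconstant $g$ that also satisfies $\oint g'/(\kappa-\lambda)\,ds=0$; altogether this imposes four linear conditions on $g$. Take $f=g'$. Then
$$\mu=-\epsilon\kappa\Big(t\oint\frac{g'^2}{(\kappa-\lambda)^2}\,ds+O(t^2)+O(\epsilon)\Big),$$
which proves the claim.

Let $P$ be the unperturbed Poincaré map of $\gamma$. Choose a small $y_0>0$ with $P(y_0)\ne y_0$. Arrange that $[0,y_0]$ and the support of the perturbation miss all other cycles of the same foliation. Now perturb so slightly that the sign of $P(y_0)-y_0$ is unchanged, and so that $\mu$ has the opposite sign. A new cycle appears through $(0,y_0)$, and all old cycles of this foliation persist. This contradicts the constancy of their number. Hence (b) holds and $\alpha\in\Sigma$. ∎
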